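\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.15in]{geometry}
\usepackage{amssymb,mathtools}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{example}{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\K}{\mathbb K}
\newcommand{\cO}{\mathcal O}
\newcommand{\fm}{\mathfrak m}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\F}{\mathrm F}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\pol}{pol}
\DeclareMathOperator{\st}{st}

\title[Spectral measures with atomic entries]{Spectral measures of complex symmetric random matrices with atomic entries on arbitrary bounded-degree graphs}
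\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove convergence of the empirical spectral distribution (ESD) for complex symmetric random matrices supported on deterministic graphs of bounded degree. The variances need not be small, and all entries may be discrete. For every locally convergent sequence of graphs of maximal degree $\Delta\ge3$, the ESD converges to the Brown measure of the local limit, provided that each atom of the diagonal law has mass less than $(\Delta-1)^{-6}$. On graphs of subexponential growth, every nonconstant diagonal law of finite variance is allowed. Both results follow from a bound on small singular values that is uniform in the dimension and in the off-diagonal entries. The proof combines a deterministic inequality for the support of small singular vectors with a local estimate that holds for all symmetric boundary conditions. We prove the local estimate over a valued field in which the spectral parameter is infinitely large, and return to $\C$ by effective quantifier elimination.
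\end{abstract}
\maketitle

\section{Introduction}

The eigenvalues of a large matrix with i.i.d.\ centered entries of variance $1/N$ fill the unit disk uniformly. This circular law goes back to Girko \cite{Gir} and Bai \cite{Bai}, and Tao and Vu \cite{TV} showed that it requires no regularity of the entry law. The main obstacle in its proof is that the logarithmic potential of the eigenvalues is sensitive to extremely small singular values of $X_N-z$; see \cite{BC}.

This obstacle is more serious when the matrix lives on a sparse deterministic support. Han and Song \cite{HS} recently compared the empirical spectral distribution (ESD) with a Brown measure for very general variance profiles. Their theorem has two essential hypotheses. The largest variance must tend to zero, so that the second moment of the determinant predicts its logarithm. The entry law must satisfy a Dini condition, so that resampling a row has an integrable effect on that logarithm. The first hypothesis excludes bounded degrees with entries of order one. The second excludes every law with an atom, and they show that atoms can destroy the conclusion \cite[Appendix B]{HS}.

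Other results for discrete entries rely on the particular form of the support. Band matrices are treated by transfer matrices \cite{GK,Han}. Sah, Sahasrabudhe and Sawhney \cite{SSS} treat sparse i.i.d.\ matrices of constant mean degree, and He and Huang \cite{HH} treat random regular digraphs. In both cases the support is itself random and exchangeable.

Here we remove both hypotheses for \emph{complex symmetric} matrices, those with $X_N^{\mathsf T}=X_N$. These matrices are in general far from normal. They include Schr\"odinger operators with complex random potentials \cite{Dav}, and they correspond to the endpoint $\kappa=1$ that is excluded from the reciprocal-pair model of \cite{HS}. We obtain three results.
\begin{enumerate}
\item On every locally convergent sequence of bounded-degree graphs, the ESD converges to the Brown measure of the limit if the diagonal law has no large atom (Theorem~\ref{thm:graphs}).
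\item On graphs of subexponential growth, this holds for every nonconstant diagonal law (Theorem~\ref{thm:subexp}).
\item For general weights, the logarithmic potential is close to its regularization, uniformly in the dimension (Theorem~\ref{thm:log}). In particular, the ESD is stable under perturbations of rank $o(N)$ within this class (Corollary~\ref{cor:rank}).
\end{enumerate}
No expansion, girth, homogeneity or unique continuation property of the support is assumed. We do not settle the case of independent atomic entries $X_{ij}$ and $X_{ji}$, nor that of two-point diagonal laws on all bounded-degree graphs.

\subsection{Main results}

Let $\mu_X$ denote the ESD of an $N\times N$ matrix $X$. Its logarithmic potential and the regularization at level $\eta>0$ are
\[
u_X(z)=\frac1N\log|\det(X-z)|,\qquad
u_{X,\eta}(z)=\frac1{2N}\log\det\bigl((X-z)^*(X-z)+\eta^2\bigr).
\]
For a square-integrable operator $x$ affiliated with a von Neumann algebra with tracial state $\tau$, put
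\[
U_{x,\eta}(z)=\tfrac12\tau\log\bigl((x-z)^*(x-z)+\eta^2\bigr),\qquad
U_x=\lim_{\eta\downarrow0}U_{x,\eta}.
\]
The function $U_x$ is subharmonic and locally integrable. The probability measure $\nu_x=(2\pi)^{-1}\nabla^2U_x$ is the Brown measure of $x$ \cite{HaS}. We write $D_R=\{|z|<R\}$, and $\mathrm dA$ denotes area.

\subsubsection{Arbitrary graphs of bounded degree}

Let $\xi$ and $h$ be complex random variables with finite second moments. Given a graph $G_N$ on $N$ vertices, set
\begin{equation}\label{eq:model}
(X_N)_{ii}=\xi_i,\qquad (X_N)_{ij}=(X_N)_{ji}=h_{\{i,j\}}\quad\text{for each edge }\{i,j\},
\end{equation}
and let all other entries vanish. The $\xi_i$ and $h_{\{i,j\}}$ are independent copies of $\xi$ and $h$. The variable $h$ may be constant or have an atom at zero.

Suppose that $N\to\infty$ and that $G_N$ converges locally, in the sense of Benjamini and Schramm, to a random rooted graph $(G,o)$. Then \eqref{eq:model} also defines a random operator $x$ on $\ell^2(G)$. It is square integrable for the trace $\tau(y)=\E\langle\delta_o,y\delta_o\rangle$ of the limiting unimodular network \cite[Section 5]{AL}.

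\begin{theorem}[Brown measure on bounded-degree graphs]\label{thm:graphs}
Let $G_N$ be a locally convergent sequence of graphs with degrees at most $\Delta$, where $\Delta\ge3$. Suppose that
\[
\max_{w\in\C}\Pr(\xi=w)<(\Delta-1)^{-6}.
\]
Then $\mu_{X_N}\Rightarrow\nu_x$ in probability.
\end{theorem}

The hypothesis holds for every atomless law, whether or not it satisfies the Dini condition. It also holds for many finitely supported laws.

\begin{example}[Expanders]
Take $h=1$, and let $\xi$ be uniform on any $65$ complex numbers. For every sequence of cubic graphs with girth tending to infinity, the ESD converges to the Brown measure of the corresponding operator on the cubic tree. The limit is the same for explicit expanders as for graphs with arbitrarily narrow bottlenecks.
\end{example}

\subsubsection{Arbitrary entry laws}

The restriction on atoms depends only on volume growth. A sequence of graphs has \emph{subexponential growth} if, for every $\lambda>1$, there is a $K$ such that all balls of radius $r$ in all the graphs have at most $K\lambda^r$ vertices.

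\begin{theorem}[Brown measure under subexponential growth]\label{thm:subexp}
Let $G_N$ be a locally convergent sequence of graphs of subexponential growth. If $\xi$ is not almost surely constant, then $\mu_{X_N}\Rightarrow\nu_x$ in probability.
\end{theorem}

\begin{example}[Bands and percolation]
The theorem covers complex symmetric band matrices of any fixed bandwidth on $\mathbb Z^d$. The limit is the same on tori and on every F\o lner sequence of domains. A variable $h$ with an atom at zero gives weighted bond percolation, where finitely supported eigenvectors can occur and unique continuation fails.
\end{example}

\subsubsection{General weights}

Let $K\ge1$, $\lambda>1$ and $0<\theta<1$. We call a random complex symmetric matrix $X$ \emph{$(K,\lambda,\theta)$-admissible} if the following conditions hold.
\begin{enumerate}
\item The off-diagonal entries are supported on a deterministic graph in which every ball of radius $r\ge0$ has at most $K\lambda^r$ vertices.
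\item $\E|X_{ij}|^2\le K$ for all $i,j$.
\item The diagonal entries are mutually independent and independent of the off-diagonal part, and $\Pr(|X_{ii}-w|\le1/K)\le\theta$ for all $i$ and all $w\in\C$.
\end{enumerate}
The off-diagonal entries may be deterministic or arbitrarily dependent, and no entry needs to be centered.

\begin{theorem}[Logarithmic comparison]\label{thm:log}
Suppose that $\theta\lambda^6<1$, and let $R\ge1$. There are $C,c,\eta_0>0$, depending only on $K,\lambda,\theta,R$, such that every $(K,\lambda,\theta)$-admissible matrix $X$, of any dimension, satisfies
\[
\E\|u_{X,\eta}-u_X\|_{L^1(D_R)}\le C\bigl(\log\log(1/\eta)\bigr)^{-c}\qquad(0<\eta\le\eta_0).
\]
\end{theorem}

Let $\|\cdot\|_\F$ be the Frobenius norm, and put $\|X\|_2=N^{-1/2}\|X\|_\F$. We say that $X_N$ \emph{converges to $x$ in $*$-distribution up to truncation} if the following holds for every $\varepsilon>0$. There are uniformly bounded random matrices $X_N'$ whose normalized $*$-moments converge in probability to those of a bounded operator $x'$, with $\limsup_N\E\|X_N-X_N'\|_2\le\varepsilon$ and $\|x-x'\|_{L^2(\tau)}\le\varepsilon$.

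\begin{corollary}[Convergence to the Brown measure]\label{cor:brown}
Let the $X_N$ be $(K,\lambda,\theta)$-admissible, with $\theta\lambda^6<1$. If $X_N$ converges to $x$ in $*$-distribution up to truncation, then $\E\|u_{X_N}-U_x\|_{L^1(D_R)}\to0$ for every $R$, and $\mu_{X_N}\Rightarrow\nu_x$ in probability.
\end{corollary}

\begin{corollary}[Stability under small rank]\label{cor:rank}
Let $X_N$ and $Y_N$ be $(K,\lambda,\theta)$-admissible, possibly on different graphs, with $\theta\lambda^6<1$. If $\E\rank(X_N-Y_N)=o(N)$, then $\int f\dd\mu_{X_N}-\int f\dd\mu_{Y_N}\to0$ in probability for every bounded continuous $f$.
\end{corollary}

For independent entries this stability fails, even in the Gaussian case \cite[Section 4.2]{HS}.

\subsection{Supports of small singular vectors}

For a matrix $X$, let $k(z,\eta)$ be the number of singular values of $X-z$ that are at most $\eta$. Define
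\begin{equation}\label{eq:Pi}
\Pi(z)=\eta^2\bigl((X-z)^*(X-z)+\eta^2\bigr)^{-1},\qquad
T(z,\eta)=\{i:\Pi(z)_{ii}\ge\eta^{1/2}\}.
\end{equation}
The matrix $\Pi(z)$ is a smoothed projection onto the small singular vectors, and $T(z,\eta)$ is their approximate support. Throughout, $\eta=e^{-L}$.

Subharmonicity alone shows that $k(z,\eta)$ is $O(N/L)$ on average over $z$. Theorem~\ref{thm:log} requires a bound that is integrable in $L$, so this estimate just fails. We gain the missing factor in two steps.

The first step is deterministic. If $T(z,\eta)$ contains a small fraction $f$ of the vertices on average, Proposition~\ref{prop:support} improves $N/L$ to about $f\log(1/f)\,N/L$. This would be easy if the support did not depend on $z$, since the small singular values would then belong to one characteristic polynomial of degree $fN$. We show that the support is essentially constant on small squares whose size is independent of $N$.

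The second step gives $f\le C(\log L)^{-1-a}$ with $a>0$ (Proposition~\ref{prop:local}). Resampling one atomic entry cannot make a probability tend to zero. We instead resample a ball of radius $r\asymp\log\log L$, and treat the rest of the graph as an arbitrary symmetric boundary condition. If $z$ were infinitely large, a resonance at the center would have to be passed inward from the boundary. Each layer of random entries would reduce the expected number of such resonances by a factor $\theta$. Now a complex number that is transcendental over the entries in the ball \emph{is} infinitely large for a suitable valuation. The argument therefore applies to generic $z$ anywhere in the plane. Quantifier elimination makes it quantitative, at a cost that depends only on the size of the ball.

\begin{remark}[Symmetry and disorder are both needed]
Let $J$ be the nilpotent shift on a path, and let $\xi$ be a variable with $|\xi|\le\varepsilon<1/2$. The nonsymmetric matrix $J+\diag(\xi_i)$ has its eigenvalues in $\{|z|\le\varepsilon\}$. Its limit is within $\varepsilon$ of a unitary, so its Brown measure lies in $\{1-\varepsilon\le|z|\le1+\varepsilon\}$.

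Next let $P=\frac12\left(\begin{smallmatrix}1&\mathrm i\\-\mathrm i&1\end{smallmatrix}\right)$, an orthogonal projection with $P^{\mathsf T}=I-P$. The matrix $J\otimes P+J^{\mathsf T}\otimes P^{\mathsf T}$ is complex symmetric, banded and nilpotent, while its limiting Brown measure is uniform on the unit circle. This is an instance of the skin effect for symmetric systems studied in physics; compare \cite{OKSS}. Add i.i.d.\ diagonal entries of any nonconstant law bounded by $\varepsilon$. By Corollary~\ref{cor:brown}, the limiting ESD then lies within distance $\varepsilon$ of the unit circle.
\end{remark}

\subsection{Related work}

The reduction of the ESD to small singular values is Girko's Hermitization \cite{Gir,BC}. \'Sniady \cite{Sni} showed that a small dense Gaussian perturbation restores convergence to the Brown measure. In our setting the noise is diagonal and may be discrete. The Brown measure is expected to describe the density of states of non-Hermitian lattices with periodic boundary conditions; see \cite{PIBB}. For random Jacobi matrices, Goldsheid and Khoruzhenko \cite{GK} describe the eigenvalue distribution by a Thouless formula.

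The bound $N/L$ is a counterpart of the log-H\"older estimate of Craig and Simon \cite{CS} and of the estimate behind L\"uck's approximation theorem \cite{Luc}. Such estimates do not give convergence of determinants, and Kammeyer \cite{Kam} recently disproved the determinant approximation conjecture for group rings. Corollary~\ref{cor:brown} gives determinant approximation, integrated in $z$, for symmetric operators with a random potential.

For self-adjoint operators with Bernoulli potentials, Wegner estimates are proved from eigenvalue monotonicity, Sperner-type inequalities and unique continuation. This approach is due to Bourgain and Kenig \cite{BK} and was developed on lattices in \cite{DS,LLZ}. Monotonicity is unavailable for complex potentials, and unique continuation is unavailable on general graphs.

Changing the absolute value of a field to create hyperbolicity is an idea of Tits \cite{Tit}. Bourgain \cite{Bou} used Galois conjugation in a related way for the one-dimensional Anderson--Bernoulli model. The use of quantifier elimination to make a qualitative semialgebraic statement effective is familiar from work on \L ojasiewicz inequalities \cite{Sol}.

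\section{Small singular values and their support}

We write $X[I,J]$ for a submatrix and $X[I]=X[I,I]$. In this section $X$ is deterministic and need not be symmetric.

\begin{proposition}[Support inequality]\label{prop:support}
There is an absolute constant $L_0$ with the following property. For every $N\times N$ matrix $X$ and all $R\ge1$, $0<\rho\le1/3$ and $L\ge L_0$, with $\eta=e^{-L}$,
\[
\int_{D_R}k(z,\eta)\dd A
\le\frac{C_R}{L}\left[\Bigl(\rho^2+\frac1L\Bigr)\bigl(N+\|X\|_\F^2\bigr)
+\log\frac1\rho\int_{D_{R+1}}|T(z,\eta)|\dd A\right].
\]
\end{proposition}

\begin{proof}
\noindent\textbf{1. A sub-mean inequality for all principal minors.}
Put $\Gamma(z)=(X-z)^*(X-z)+\eta^2$ and $\phi=\log\det\Gamma$. By the Cauchy--Binet formula, each principal minor of $\Gamma(z)$ is a sum of squared moduli of polynomials in $z$. Its logarithm is therefore subharmonic. Jacobi's identity gives, for every index set $I$,
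\[
\log\det\Pi(z)[I]+\phi(z)=2|I|\log\eta+\log\det\Gamma(z)[I^c].
\]
Write $\langle g\rangle_w$ for the mean of $g$ on the disk with center $w$ and radius $\rho$, and put $\beta(w)=\langle\phi\rangle_w-\phi(w)\ge0$. The sub-mean inequality and Hadamard's inequality yield
\begin{equation}\label{eq:submean}
\log\det\Pi(w)[I]\le\beta(w)+\langle\log\det\Pi[I]\rangle_w
\le\beta(w)+\sum_{i\in I}\langle\log\Pi_{ii}\rangle_w .
\end{equation}
The error $\beta(w)$ is the same for all $I$. It is the convolution of $\nabla^2\phi$ with a nonnegative kernel of integral $\rho^2/8$. Since $\phi(z)=2N\log|z|+O(1)$ at infinity, $\nabla^2\phi$ has mass $4\pi N$. Hence
\begin{equation}\label{eq:beta}
\int_\C\beta\dd A=\frac\pi2\rho^2N.
\end{equation}

\smallskip\noindent\textbf{2. A common support on each square.}
Tile the plane by squares of side $\rho$. Let $Q$ be a square meeting $D_R$, and let $Q^*\subset D_{R+1}$ be the concentric square of side $3\rho$. Let $U=U_Q$ be the set of indices $i$ for which $\{z\in Q^*:i\in T(z,\eta)\}$ has area at least $\pi\rho^2/2$. Then
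\begin{equation}\label{eq:U}
\rho^2|U|\le\int_{Q^*}|T(z,\eta)|\dd A .
\end{equation}

Fix $w\in Q$. If $i\notin U$, then $\log\Pi_{ii}\le-L/2$ on at least half of the disk of radius $\rho$ about $w$, and $\log\Pi_{ii}\le0$ everywhere. Thus \eqref{eq:submean} gives $\det\Pi(w)[I]\le e^{\beta(w)}\eta^{|I|/4}$ for all $I\subset U^c$. Summing over $I$, we obtain
\[
\det\bigl(1+\eta^{-1/8}\Pi(w)[U^c]\bigr)
=\sum_{I\subset U^c}\eta^{-|I|/8}\det\Pi(w)[I]\le e^{\beta(w)}(1+\eta^{1/8})^N .
\]
The number $k_1(w)$ of eigenvalues of $\Pi(w)[U^c]$ above $\eta^{1/16}$ therefore satisfies
\begin{equation}\label{eq:k1}
k_1(w)\le\frac{16}{L}\bigl(\beta(w)+N\eta^{1/8}\bigr).
\end{equation}

Let $P$ be the spectral projection of $(X-w)^*(X-w)$ onto $[0,\eta^2]$. It has rank $k(w,\eta)$, and $P\le2\Pi(w)$. The matrices $P\mathbf1_{U^c}P$ and $P[U^c]$ have the same nonzero eigenvalues. Hence the range of $P$ has a subspace of codimension at most $k_1(w)$ on which $\|v_{U^c}\|^2\le2\eta^{1/16}\|v\|^2$.

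Let $k_2\le\|X\|_\F^2/L^2$ be the number of singular values of $X[U,U^c]$ above $L$. After imposing $k_2$ further linear conditions, we also have $\|X[U,U^c]v_{U^c}\|\le L\|v_{U^c}\|$. For large $L$, every vector in the resulting subspace satisfies $\|v_U\|\ge\|v\|/2$ and
\[
\|(X[U]-w)v_U\|\le\bigl(\eta+\sqrt2L\eta^{1/32}\bigr)\|v\|\le\eta^{1/40}\|v_U\|.
\]
So $X[U]-w$ has at least $k(w,\eta)-k_1(w)-k_2$ singular values that are at most $\eta^{1/40}$.

\smallskip\noindent\textbf{3. Averaging a monic polynomial.}
For the other singular values we use $\max(1,\sigma)\le\rho^{-1}e^{\rho^2\sigma^2/2}$. This gives
\[
\log|\det(X[U]-w)|\le-\frac L{40}\bigl(k(w,\eta)-k_1(w)-k_2\bigr)
+|U|\log\frac1\rho+\frac{\rho^2}2\|X-w\|_\F^2 .
\]
The set $U$ does not depend on $w\in Q$. For every $\alpha\in\C$, the mean of $\log|w-\alpha|$ over $Q$ is at least $\log\rho-C$. The mean of the left side is therefore at least $-C|U|\log(1/\rho)$, and
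\[
\int_Qk(w,\eta)\dd A\le\frac{C\log(1/\rho)}L\rho^2|U|
+\int_Q\Bigl(k_1(w)+k_2+\frac{20\rho^2}{L}\|X-w\|_\F^2\Bigr)\dd A .
\]
Sum over $Q$ and apply \eqref{eq:beta}, \eqref{eq:U} and \eqref{eq:k1}. Almost every point lies in at most nine squares $Q^*$, and $\eta^{1/8}\le1/L$ for large $L$. This proves the proposition.
\end{proof}

\section{The local estimate}

The aim of this section is the following bound on the approximate support.

\begin{proposition}[Probability of belonging to the support]\label{prop:local}
Suppose that $\theta\lambda^6<1$, and let $R\ge1$. There are $C,L_1$ and $a\in(0,1]$, depending only on $K,\lambda,\theta,R$, such that for every $(K,\lambda,\theta)$-admissible matrix, every vertex $o$ and every $L\ge L_1$,
\[
\int_{D_R}\Pr\bigl(o\in T(z,e^{-L})\bigr)\dd A\le C(\log L)^{-1-a}.
\]
\end{proposition}

We work on a \emph{layered set}, by which we mean a finite disjoint union $B=S_0\cup\dots\cup S_r$ with $S_0=\{o\}$. Empty layers are allowed. A matrix $H$ on $B$ is \emph{layered} if it is symmetric and $H[S_j,S_l]=0$ whenever $|j-l|\ge2$. A \emph{boundary condition} is a symmetric matrix $\Sigma$ supported on $S_r\times S_r$. A matrix $M$ on $B$ is \emph{regular} if $M[S_j\cup\dots\cup S_r]$ is invertible for every $0\le j\le r$.

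\subsection{An infinitely large spectral parameter}

Let $\cO$ be a valuation ring of a field $\K$. Thus $\alpha\in\cO$ or $\alpha^{-1}\in\cO$ for every nonzero $\alpha\in\K$. Let $\fm$ be its maximal ideal, and denote reduction modulo $\fm$ by a bar. We regard elements of $\cO$ as bounded and all other elements as infinite.

\begin{lemma}[Decay of resonances across layers]\label{lem:layers}
Let $H$ be a layered matrix over $\cO$, let $\Sigma$ be a boundary condition over $\K$, and let $z\in\K\setminus\cO$. Let $(x_i)_{i\in B}$ be independent finitely supported variables in $\cO$ such that each $\bar x_i$ takes every value with probability at most $\theta$. Suppose that
\[
M=H+\diag(x_i)-z+\Sigma
\]
is always regular. Then $\Pr\bigl((M^{-1})_{oo}\notin\cO\bigr)\le\theta^{r+1}|S_r|$.
\end{lemma}

\begin{proof}
For a matrix $Y$ over $\K$, let $\pol Y$ be the least rank of $Y-Y'$, where $Y'$ ranges over matrices with entries in $\cO$. Eliminate the layers from the outside, starting with $\Sigma_r=\Sigma[S_r]$:
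\[
M_j=H[S_j]+\diag(x_i)_{i\in S_j}-z+\Sigma_j,\qquad
\Sigma_{j-1}=-H[S_{j-1},S_j]\,M_j^{-1}\,H[S_j,S_{j-1}].
\]
These Schur complements are symmetric, and each $M_j$ is invertible by regularity. We have $\pol\Sigma_{j-1}\le\pol M_j^{-1}$ and $\pol\Sigma_r\le|S_r|$. Moreover, $\pol M_0^{-1}$ is the indicator of the event in the lemma. It thus suffices to show that, conditionally on the variables in $S_{j+1}\cup\dots\cup S_r$,
\begin{equation}\label{eq:contract}
\E\pol M_j^{-1}\le\theta\pol\Sigma_j .
\end{equation}

\smallskip\noindent\textbf{1. The resonant directions.}
Put $s=|S_j|$ and $Y=H[S_j]-z+\Sigma_j$. Consider the module
\[
\mathcal L=\{v\in\cO^s:Yv\in\cO^s\}=\{v\in\cO^s:M_jv\in\cO^s\}.
\]
It does not depend on the variables in $S_j$. Let $p$ be the dimension of its reduction $\bar{\mathcal L}\subset(\cO/\fm)^s$. We claim that $p\le\pol\Sigma_j$.

Write $\Sigma_j=\Sigma'+\Sigma''$, where $\Sigma'$ has entries in $\cO$ and $\rank\Sigma''=\pol\Sigma_j$. Since $z^{-1}\in\fm$, every $v\in\mathcal L$ satisfies
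\[
v-z^{-1}\Sigma''v=z^{-1}(H[S_j]+\Sigma'-Y)v\in\fm^s .
\]
So each element of $\bar{\mathcal L}$ is the reduction of a vector of $\cO^s$ in the range of $\Sigma''$. Vectors with linearly independent reductions are linearly independent over $\K$, which proves the claim.

Choose $v_1,\dots,v_p\in\mathcal L$ and distinct coordinates $i_1,\dots,i_p$ such that $\bar v_b(i_c)=\delta_{bc}$. These choices can be made without looking at the variables in $S_j$. Define a matrix over $\cO$ by $W_{bc}=v_b^{\mathsf T}M_jv_c$. Its reduction has the form
\begin{equation}\label{eq:W}
\bar W=W'+\diag(\bar x_{i_1},\dots,\bar x_{i_p}),
\end{equation}
where $W'$ does not depend on $x_{i_1},\dots,x_{i_p}$.

\smallskip\noindent\textbf{2. Poles of the inverse give kernel vectors.}
Suppose that $v\in\cO^s$ and $M_jv\in\fm^s$. Then $v\in\mathcal L$, so $v=\sum_c\gamma_cv_c+w$ with $\gamma_c\in\cO$ and $w\in\fm^s$. By symmetry, $v_b^{\mathsf T}M_jw=(M_jv_b)^{\mathsf T}w\in\fm$. It follows that $\bar W\bar\gamma=0$. The reductions of such vectors $v$ therefore span a space of dimension at most $\dim\ker\bar W$.

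Among finitely many elements of $\K$, one divides all the others over $\cO$. Pivoting on such an entry and iterating, we get $M_j=P\diag(d_l)P'$ with $P,P'\in\mathrm{GL}_s(\cO)$. The columns of $P'^{-1}$ for which $d_l\in\fm$ are vectors of the kind just considered, and their reductions are independent. For all other $l$ we have $d_l^{-1}\in\cO$. Hence
\[
\pol M_j^{-1}\le\#\{l:d_l\in\fm\}\le\dim\ker\bar W .
\]

\smallskip\noindent\textbf{3. The random diagonal.}
Condition on all variables except $x_{i_1},\dots,x_{i_p}$. Starting from $I=\varnothing$, examine $b=1,\dots,p$ in order, and add $b$ to $I$ if $\det\bar W[I\cup\{b\}]\ne0$. By \eqref{eq:W}, this determinant is affine in $\bar x_{i_b}$, with leading coefficient $\det\bar W[I]\ne0$. Each index is thus rejected with probability at most $\theta$. The number of rejected indices is at least $\dim\ker\bar W$. So $\E\dim\ker\bar W\le\theta p$, which proves \eqref{eq:contract}.
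\end{proof}

\subsection{Return to the complex plane}

We use the following case of the quantifier elimination theorem of Basu, Pollack and Roy \cite[Theorem 14.16]{BPR}; see also \cite[Section 2.5]{Bas}.

\begin{theorem}[Effective quantifier elimination]\label{thm:QE}
Consider a prenex formula over $\R$ with one free variable and at most three blocks of quantifiers, of sizes $k_i$, and put $\varkappa=\prod_i(k_i+1)$. Suppose that its quantifier-free part is a Boolean combination of sign conditions on $s$ real polynomials of degree at most $d$, where $s,d\ge2$. Then the formula is equivalent to a Boolean combination of sign conditions on at most $(sd)^{C\varkappa}$ univariate polynomials of degree at most $d^{C\varkappa}$. If the input polynomials have integer coefficients of bit size at most $b$, the output polynomials may be taken to have integer coefficients of bit size at most $b\,d^{C\varkappa}$. The constant $C$ is absolute.
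\end{theorem}

Fix $0<\theta<1$, an integer $n$ and a layered set with $|B|\le n$. Let $\mathcal D$ be the set of pairs $\mathbf d=(H,y)$, where $H$ is a complex layered matrix and $y=(y_{ib})\in\C^{B\times[n]}$, such that
\begin{equation}\label{eq:data}
|H_{ij}|\le n^{10},\qquad|y_{ib}|\le n^{10},\qquad
\#\{c:|y_{ib}-y_{ic}|<n^{-10}\}\le\theta n
\end{equation}
for all $i,j,b$. For $\omega\in[n]^B$, put
\[
M^\omega=H+\diag(y_{i\omega_i})-z+\Sigma .
\]
Let $\Pr_\omega$ be the uniform law on $[n]^B$. We call $z$ \emph{$t$-exceptional for $\mathbf d$} if $|z|\le n^{10}$ and there is a complex boundary condition $\Sigma$ such that every $M^\omega$ is regular and
\[
{\Pr}_\omega\bigl(|((M^\omega)^{-1})_{oo}|>t\bigr)>n\theta^r .
\]
The matrix $\Sigma$ may depend on $z$, and its size is unrestricted.

\begin{lemma}[The exceptional set]\label{lem:exceptional}
Put $t_n=\exp(\exp(n^{9/2}))$. If $n$ exceeds an absolute constant, then for every $\mathbf d\in\mathcal D$ the set $Z(\mathbf d)$ of $t_n$-exceptional points has area at most $e^{-n}$.
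\end{lemma}

\begin{proof}
Put $\delta=2^{-n^4}$. Let $\mathcal T$ be the set of $t\ge1$ for which there are $\mathbf d\in\mathcal D$ and $w\in\C$ such that every point of the segment $w+[0,\delta]$ is $t$-exceptional for $\mathbf d$.

\smallskip\noindent\textbf{1. The set $\mathcal T$ is bounded.}
Suppose that $t^{(l)}\in\mathcal T$ tends to infinity, with witnesses $\mathbf d^{(l)}$ and $w^{(l)}$. Let $\K$ be the ultrapower of $\C$ along a nonprincipal ultrafilter on the indices $l$. Let $\cO_1\subset\K$ be the ring of classes of bounded sequences, and let $\st:\cO_1\to\C$ be the limit map. The witnesses define $H$, $y$ and $w$, all with entries in $\cO_1$.

Let $F\subset\C$ be the countable field generated by the numbers $\st H_{ij}$ and $\st y_{ib}$. Choose $u\in[0,\delta]$ such that $z_0=\st w+u$ is transcendental over $F$. Extend the degree valuation of $F(z_0)$ to $\C$. This gives a valuation ring $\cO_2$ of $\C$ with $F\subset\cO_2$ and $z_0\notin\cO_2$.

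The ring $\cO=\st^{-1}(\cO_2)$ is a valuation ring of $\K$. Indeed, if $\alpha\notin\cO_1$, then $\st(\alpha^{-1})=0$. If $\alpha\in\cO_1\setminus\cO$, then $\st\alpha\ne0$ and $\st(\alpha^{-1})=(\st\alpha)^{-1}\in\cO_2$.

The entries of $H$ and $y$ lie in $\cO$, whereas $z=w+u$ does not. An element whose limit is a nonzero member of $F$ is a unit of $\cO$. Thus $y_{ib}$ and $y_{ic}$ can have the same reduction only if $\st(y_{ib}-y_{ic})=0$. By \eqref{eq:data}, for each $i$ a residue class contains $y_{ib}$ for at most $\theta n$ indices $b$.

For each $l$, choose a boundary condition showing that $w^{(l)}+u$ is $t^{(l)}$-exceptional. These define a boundary condition $\Sigma$ over $\K$ for which all $M^\omega$ are regular. Since $[n]^B$ is finite, the set of $\omega$ for which the resolvent entry exceeds $t^{(l)}$ in modulus is constant along the ultrafilter. Hence $((M^\omega)^{-1})_{oo}\notin\cO_1$ with probability greater than $n\theta^r$. As $\cO\subset\cO_1$, this contradicts Lemma~\ref{lem:layers}.

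\smallskip\noindent\textbf{2. An effective bound.}
Split all complex variables into real and imaginary parts. Regularity is the nonvanishing of at most $n$ determinants. By Cramer's rule, the inequality for the resolvent entry is
\[
|\det M^\omega[B\setminus\{o\}]|^2>t^2|\det M^\omega|^2 .
\]
The counting conditions in \eqref{eq:data} and in the definition of an exceptional point are Boolean combinations of polynomial inequalities. So $t\in\mathcal T$ is expressed by a formula with prefix $\exists(\mathbf d,w)\,\forall u\,\exists\Sigma$, whose blocks have sizes $O(n^2)$, $1$ and $O(n^2)$. It involves at most $n^{2n}$ integer polynomials, of degree $O(n)$ and bit size $O(n^4)$.

By Theorem~\ref{thm:QE}, the set $\mathcal T$ is defined by univariate integer polynomials of bit size at most $\exp(Cn^4\log n)$. Their signs are constant beyond their largest real root. Since $\mathcal T$ is bounded, Cauchy's bound on roots shows that its elements are at most $\exp(\exp(Cn^4\log n))$. In particular, $t_n\notin\mathcal T$ for large $n$.

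\smallskip\noindent\textbf{3. From segments to area.}
Fix $\mathbf d$ and a horizontal line. The intersection of this line with $Z(\mathbf d)$ is defined by a formula with the single block $\exists\Sigma$. By Theorem~\ref{thm:QE}, it is a union of at most $\exp(Cn^3\log n)$ intervals and points. Each interval has length at most $\delta$, because $t_n\notin\mathcal T$. The area of $Z(\mathbf d)$ is therefore at most $2n^{10}\exp(Cn^3\log n)\,\delta\le e^{-n}$.
\end{proof}

\subsection{From the resolvent to singular vectors}

A small singular vector need not produce a large diagonal resolvent entry, because contributions of different vectors can cancel. We remove such cancellations by an auxiliary perturbation of size $\eta$. To keep the cost independent of $N$, we first compress the exterior of the ball.

\begin{proof}[Proof of Proposition~\ref{prop:local}]
Choose $a\in(0,1]$ such that $\theta_1:=\lambda^{-6-5a}>\theta$. Set
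\[
r=\left\lfloor\frac{\log\log L}{5\log\lambda}\right\rfloor,\qquad n=\lceil K\lambda^r\rceil .
\]
Then $n\asymp(\log L)^{1/5}$, and for large $L$,
\begin{equation}\label{eq:scales}
n\theta_1^r\le C(\log L)^{-1-a},\qquad t_n\le e^{\sqrt L},\qquad n+2n^n\le L .
\end{equation}
Let $B$ be the ball of radius $r$ about $o$, layered by the distance from $o$. We use Lemma~\ref{lem:exceptional} with $\theta_1$ in place of $\theta$.

\smallskip\noindent\textbf{1. Reduction to finitely many configurations.}
For each $i\in B$, take independent copies $y_{i1},\dots,y_{in}$ of $X_{ii}$. We may realize $X_{ii}=y_{i\omega_i}$, where $\omega$ is uniform on $[n]^B$ and independent of everything else. Let $H_0$ be the off-diagonal part of $X[B]$, and let $\mathcal G$ be the event $(H_0,y)\in\mathcal D$.

For large $L$ we have $n^{-10}\le1/K$. Given $y_{ib}$, the other samples at $i$ then fall within $n^{-10}$ of it independently, each with probability at most $\theta<\theta_1$. The inequalities of Hoeffding and Markov give
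\begin{equation}\label{eq:G}
\Pr(\mathcal G^c)\le n^2e^{-cn}+2Kn^{-18}\le C(\log L)^{-2}.
\end{equation}
Condition on all variables except $\omega$, assume $\mathcal G$, and fix $z\in D_R$. Write $A^\omega=X-z$, and let $\Omega$ be the set of $\omega$ for which $o\in T(z,\eta)$.

\smallskip\noindent\textbf{2. Compression of the exterior.}
For $\omega\in\Omega$, put $v^\omega=\Pi e_o/\Pi_{oo}^{1/2}$, where $\Pi$ is formed from $A^\omega$ as in \eqref{eq:Pi}. Then $(v^\omega)^*\Pi^{-1}v^\omega=1$, so
\[
\|v^\omega\|\le1,\qquad\|A^\omega v^\omega\|\le\eta,\qquad|v^\omega_o|^2\ge\eta^{1/2}.
\]
Let $E\subset\R^{B^c}$ be spanned by the real and imaginary parts of the restrictions of all the $v^\omega$ to $B^c$. Let $O$ be the real matrix whose columns are the $e_i$, $i\in B$, followed by an orthonormal basis of $E$. It has $m\le n+2n^n\le L$ columns and does not depend on $\omega$. We also use $E$ to denote the indices of the added columns.

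Let $\zeta_1,\dots,\zeta_m$ be independent and uniform on the unit disk. Define the symmetric matrices
\[
\widetilde A^\omega=O^{\mathsf T}A^\omega O+\eta\diag(\zeta_j),\qquad G^\omega=(\widetilde A^\omega)^{-1}.
\]
Almost surely, all principal minors of all the $\widetilde A^\omega$ are nonzero. The matrix
\[
\Sigma=-\widetilde A^\omega[B,E]\,\widetilde A^\omega[E]^{-1}\,\widetilde A^\omega[E,B]
\]
does not depend on $\omega$. It is a boundary condition, since only vertices of $S_r$ have neighbors outside $B$. The Schur complement of $\widetilde A^\omega[E]$ is therefore a regular matrix $M^\omega$ with data
\[
\mathbf d_\zeta=\bigl(H_0+\eta\diag(\zeta_i)_{i\in B},\,y\bigr)\in\mathcal D .
\]
By the definition of the exceptional set,
\begin{equation}\label{eq:upper}
{\Pr}_{\omega,\zeta}\bigl(|G^\omega_{oo}|>t_n\bigr)\le n\theta_1^r+{\Pr}_\zeta\bigl(z\in Z(\mathbf d_\zeta)\bigr).
\end{equation}

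\smallskip\noindent\textbf{3. A small singular vector forces a large diagonal entry.}
Fix $\omega\in\Omega$, and drop it from the notation. The vector $\tilde v=O^{\mathsf T}v$ satisfies $O\tilde v=v$. Hence $\|\widetilde A\tilde v\|\le2\eta$, and $v_o=(G\widetilde A\tilde v)_o$. The Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:row}
\max_j|G_{oj}|^2\ge\frac{\eta^{-3/2}}{4m}.
\end{equation}
Write $G_{oo}=p/q$, where $q=\det\widetilde A$ and $p$ is the principal minor with $o$ deleted. Let $\partial_j$ be the derivative in $\zeta_j$. Because $G$ is symmetric,
\[
-\eta\,G_{oj}^2=\partial_jG_{oo}=G_{oo}\left(\frac{\partial_jp}p-\frac{\partial_jq}q\right).
\]
Both $p$ and $q$ are affine in $\zeta_j$. Each of the two quotients is thus zero or of the form $1/(\zeta_j-\alpha)$, with $\alpha$ independent of $\zeta_j$. It exceeds $2\sqrt m$ in modulus with probability at most $1/(4m)$.

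With probability at least $1/2$, we therefore have $\eta|G_{oj}|^2\le4\sqrt m\,|G_{oo}|$ for all $j$. On this event, \eqref{eq:row} and \eqref{eq:scales} show that, for large $L$,
\[
|G_{oo}|\ge\frac{\eta^{-1/2}}{16m^{3/2}}\ge\frac{e^{L/2}}{16L^{3/2}}>t_n .
\]
Together with \eqref{eq:upper}, this proves that on $\mathcal G$,
\[
{\Pr}_\omega\bigl(o\in T(z,\eta)\bigr)\le2n\theta_1^r+2{\Pr}_\zeta\bigl(z\in Z(\mathbf d_\zeta)\bigr).
\]
The data $\mathbf d_\zeta$ do not depend on $z$, and the relation $z\in Z(\mathbf d)$ is semialgebraic, hence measurable. By Fubini's theorem and Lemma~\ref{lem:exceptional}, the last term has integral at most $2e^{-n}$ over $D_R$. Remove the conditioning and apply \eqref{eq:scales} and \eqref{eq:G} to finish the proof.
\end{proof}

\section{Proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{thm:log}]
Admissibility gives $\E\|X\|_\F^2\le K^2\lambda N$. Take expectations in Proposition~\ref{prop:support} with $\rho=1/\log L$, and apply Proposition~\ref{prop:local} on $D_{R+1}$. For large $L$ we obtain
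\begin{equation}\label{eq:wegner}
\frac1N\int_{D_R}\E k(z,e^{-L})\dd A\le\frac{C\log\log L}{L(\log L)^{1+a}}\le\frac C{L(\log L)^{1+a/2}} .
\end{equation}
Expanding both potentials in singular values gives
\[
0\le u_{X,\eta}(z)-u_X(z)=\frac1N\int_0^\infty k(z,t)\frac{\eta^2}{t(t^2+\eta^2)}\dd t .
\]
The range $t\ge\sqrt\eta$ contributes at most $\frac12\log(1+\eta)$. The remaining range contributes at most $N^{-1}\int_{\frac12\log(1/\eta)}^\infty k(z,e^{-L})\dd L$. Integrating \eqref{eq:wegner} in $L$ proves the theorem with $c=a/2$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:brown}]
Fix $\eta>0$. The function $t\mapsto\frac12\log(t^2+\eta^2)$ is $(2\eta)^{-1}$-Lipschitz, and the singular-value function of an operator depends $1$-Lipschitz on the operator in the $L^2$ norms. Replacing $X_N$ by $X_N'$ therefore changes the regularized potential by at most $\|X_N-X_N'\|_2/(2\eta)$. The analogous bound holds for $x$ and $x'$.

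For the bounded approximants, polynomial approximation and convergence of $*$-moments give $\E|u_{X_N',\eta}(z)-U_{x',\eta}(z)|\to0$ at every $z$. By dominated convergence, and then letting $\varepsilon\downarrow0$,
\[
\E\|u_{X_N,\eta}-U_{x,\eta}\|_{L^1(D_R)}\longrightarrow0 .
\]
As $\eta\downarrow0$, the functions $U_{x,\eta}$ decrease to $U_x$ and so converge in $L^1(D_R)$. Theorem~\ref{thm:log} is uniform in $N$, and hence $\E\|u_{X_N}-U_x\|_{L^1(D_R)}\to0$.

For smooth compactly supported $f$,
\[
\int f\dd(\mu_{X_N}-\nu_x)=\frac1{2\pi}\int(\nabla^2f)(u_{X_N}-U_x)\dd A ,
\]
which tends to zero in probability. Since $\nu_x$ is a probability measure, weak convergence in probability follows.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:graphs} and~\ref{thm:subexp}]
Let $\theta_0$ be the largest mass of an atom of $\xi$. By tightness and compactness, $\sup_w\Pr(|\xi-w|\le t)$ decreases to $\theta_0$ as $t\downarrow0$.

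In Theorem~\ref{thm:graphs}, balls of radius $r$ have at most $3(\Delta-1)^r$ vertices, and we take $\lambda=\Delta-1$. In Theorem~\ref{thm:subexp}, we have $\theta_0<1$, and we take $\lambda>1$ close enough to one that $\theta_0\lambda^6<1$. In either case, choose $\theta\in(\theta_0,\lambda^{-6})$. For large $K$, all the $X_N$ are $(K,\lambda,\theta)$-admissible.

Truncate $\xi$ and $h$ at a fixed level. The resulting matrices are uniformly bounded, and the truncation errors are small in mean square when the level is large. A normalized $*$-moment of a truncated matrix is an average over vertices of a bounded function of a ball of fixed radius. Its mean converges to the corresponding moment of the truncated operator, by local convergence. Its variance is $O(1/N)$, by independence and the degree bound. Corollary~\ref{cor:brown} now applies.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:rank}]
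Put $k=\rank(X_N-Y_N)$ and $g(t)=\frac12\log(1+t^2/\eta^2)$. The function $g$ is increasing, and $0\le g(t)\le t/(2\eta)$. With singular values in decreasing order, $\sigma_{j+k}(X_N-z)\le\sigma_j(Y_N-z)$, and the same holds with the two matrices exchanged. Applying the Cauchy--Schwarz inequality to the $k$ largest singular values gives
\[
|u_{X_N,\eta}(z)-u_{Y_N,\eta}(z)|\le\frac{\sqrt{k/N}}{2\eta}\bigl(\|X_N-z\|_2+\|Y_N-z\|_2\bigr).
\]
The expectation of the right side tends to zero for fixed $\eta$, uniformly on $D_R$. Theorem~\ref{thm:log} then gives $\E\|u_{X_N}-u_{Y_N}\|_{L^1(D_R)}\to0$, which proves the assertion for smooth compactly supported $f$. By Schur's inequality, both expected ESDs have bounded second moments. This extends the assertion to all bounded continuous $f$.
\end{proof}

\end{document}
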